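\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\area}{{\rm area}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\scg}{{\rm scg}}
\newcommand{\length}{{\rm length}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Shortest closed geodesics on convex surfaces]{Sharp upper bounds on the length of the shortest closed geodesic on convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every nonnegatively curved two-sphere, the product of the diameter and the length of the shortest closed geodesic is at most twice the area.
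This inequality is sharp, and it becomes an equality in the limit of doubled triangles, including the Calabi-Croke sphere.
It implies the Calabi-Croke conjecture for all convex surfaces whose area is at most $\sqrt{3}/2$ times the square of their diameter.
We also show that two shortest closed geodesics on a positively curved sphere meet in exactly two points.
This yields a second sharp inequality, which is an equality for Zoll metrics and proves the conjecture when shortest closed geodesics fill three quarters of the unit tangent bundle.
Neither inequality requires any curvature pinching.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the sharp comparison between the area of a Riemannian two-sphere~$M$ and the quantity
\[
\scg(M) = \min \{ \length(\gamma) \mid \gamma \mbox{ is a nonconstant closed geodesic of } M \}.
\]
Metrics are smooth unless stated otherwise.
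We denote the Gauss curvature by~$K$ and call~$M$ a \emph{convex surface} if $K \geq 0$.

Croke~\cite{cro88} discovered that the ratio $\scg(M)/\sqrt{\area(M)}$ is bounded, and Rotman~\cite{rot} showed that it is at most~$4\sqrt{2}$.
The Calabi-Croke conjecture predicts that
\begin{equation} \label{eq:CC}
\scg(M) \leq 2^{\frac{1}{2}} \, 3^{\frac{1}{4}} \, \sqrt{\area(M)}.
\end{equation}
The expected extremal is the double of a flat equilateral triangle, known as the Calabi-Croke sphere.
The conjecture is open even for convex surfaces, on which the shortest closed geodesics are simple by a theorem of Calabi and Cao~\cite{CC}.

Sharp results are available in three situations.
Balacheff~\cite{bal} and Sabourau~\cite{sab} proved~\eqref{eq:CC} for metrics close to the Calabi-Croke sphere.
Abbondandolo, Bramham, Hryniewicz and Salom\~ao~\cite{ABHS} proved the stronger bound $\scg(M)^2 \leq \pi \, \area(M)$ when the curvature is $\delta$-pinched with $\delta > (4+\sqrt{7})/8$.
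Finally, Jabbour and Sabourau~\cite{JS} established~\eqref{eq:CC} for complete spheres of finite area with three punctures, confirming one case of a conjecture of Beach and Rotman~\cite{BR}.
The arguments of~\cite{bal}, \cite{sab} and~\cite{JS} apply Loewner's inequality to a torus ramified over three distinguished points, which a general sphere does not provide.

\medskip

Our main result is an inequality which holds on every convex surface and has the Calabi-Croke sphere as an extremal.

\begin{theorem} \label{theo:main}
Every convex surface~$M$ satisfies
\begin{equation} \label{eq:main}
\scg(M) \cdot \diam(M) \leq 2 \, \area(M).
\end{equation}
The constant~$2$ cannot be lowered.
\end{theorem}

Equality is approached by rounding off the three vertices of the double of any flat triangle; see Proposition~\ref{prop:sharp}.
The inequality~\eqref{eq:main} is an intrinsic counterpart of Kubota's inequality~\cite{kub}, which bounds the product of the width and the diameter of a plane convex body by twice its area.
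Upper bounds on~$\scg(M)$ by the diameter alone can be found in~\cite{cro88} and, for convex surfaces, in~\cite{AV}.

\medskip

The area of the Calabi-Croke sphere is $\frac{\sqrt{3}}{2}$ times the square of its diameter.
Theorem~\ref{theo:main} settles the conjecture for every convex surface which is at least as elongated.

\begin{corollary} \label{coro:CC}
The Calabi-Croke inequality~\eqref{eq:CC} holds for every convex surface~$M$ with
\[
\area(M) \leq \tfrac{\sqrt{3}}{2} \, \diam(M)^2,
\]
and its constant is the best possible in this class.
\end{corollary}

We then turn to the relative position of the shortest closed geodesics.
On a closed orientable surface of positive genus, two shortest noncontractible loops meet at most once.
On a hyperbolic surface with cusps, two shortest closed geodesics meet at most twice; see~\cite{FP}.
These facts are proved by cutting and pasting, using that the curves minimize the length among essential loops.
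On a positively curved sphere, no closed geodesic is even a local minimum, so producing shorter curves gives no contradiction.
We show that the analogous statement nevertheless holds.
A closed geodesic is said to be \emph{unstable} if its Morse index is positive.

\begin{theorem} \label{theo:cross}
Let $M$ be a Riemannian two-sphere, with no assumption on its curvature.
Two unstable simple closed geodesics of length~$\scg(M)$ with distinct images meet in at most two points.

In particular, if $K>0$, any two shortest closed geodesics with distinct images meet in exactly two points.
\end{theorem}

Combined with integral geometry, this gives a bound which is effective for a different class of metrics, modeled on Zoll spheres.

\begin{theorem} \label{theo:many}
Let $M$ be a two-sphere with $K>0$.
Suppose that the unit vectors tangent to shortest closed geodesics make up a proportion $p>0$ of the Liouville measure.
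Then
\begin{equation} \label{eq:many}
\scg(M)^2 \leq \frac{(\pi p)^2}{\pi p - \sin (\pi p)} \, \area(M).
\end{equation}
Equality holds for Zoll metrics, for which $p=1$ and the constant is~$\pi$.
If $p \geq \frac{3}{4}$, then $M$ satisfies~\eqref{eq:CC}.
\end{theorem}

These results fall short of the full Calabi-Croke conjecture.
We do not prove~\eqref{eq:CC} for the convex surfaces outside the two classes above, nor for metrics whose curvature changes sign.

\medskip

No ramified cover is used in the proofs.
For Theorem~\ref{theo:main}, we slice the surface by the level sets of the difference of two squared distance functions.
Two classical comparison theorems bound the length of almost every slice, and Croke's solution~\cite{cro82} of Poincar\'e's isoperimetric problem turns this bound into a closed geodesic.
For Theorem~\ref{theo:cross}, we cut and paste two entire sweepouts and conclude by a parity count.
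The idea of resolving crossings in a family of curves and applying a parity argument is due to Chambers and Liokumovich~\cite{CL}, who used it for one-parameter families to convert homotopies into isotopies.
Here there are two parameters, and the resolutions are weighted by binomial coefficients modulo~$2$.

\section{Comparison geometry and Poincar\'e's isoperimetric problem} \label{sec:background}

We collect here the classical results on which Theorem~\ref{theo:main} rests.

\medskip

Given a point~$x$ of~$M$, let
\[
f_x = \tfrac{1}{2} \, d(x,\cdot)^2.
\]
This function is Lipschitz.
The cut locus of~$x$ is closed and has zero area.
Outside of it, $f_x$ is smooth and $-\nabla f_x(z)$ is the initial velocity of the minimizing geodesic $[0,1] \to M$ from~$z$ to~$x$.

The first two items below are forms of Toponogov's theorem and the third one is the Laplacian comparison theorem; see~\cite{pet}.

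\begin{theorem} \label{theo:comp}
Let $M$ be a convex surface and $x,y \in M$.
\begin{enumerate}
\item Outside the cut loci of~$x$ and~$y$, we have $|\nabla f_x - \nabla f_y| \geq d(x,y)$. \label{comp1}
\item For every unit speed geodesic~$c$, the function $r \mapsto f_y(c(r)) - \frac{1}{2} r^2$ is concave. \label{comp2}
\item We have $\Delta f_x \leq 2$ in the sense of distributions. That is, every nonnegative Lipschitz function~$\varphi$ on~$M$ satisfies \label{comp3}
\[
- \int_M \langle \nabla f_x, \nabla \varphi \rangle \leq 2 \int_M \varphi.
\]
\end{enumerate}
\end{theorem}

The next result was proposed by Poincar\'e and proved by Croke; see also~\cite{HM}.

\begin{theorem}[\cite{cro82}] \label{theo:poincare}
Let $M$ be a two-sphere with $K>0$.
Among the smooth simple closed curves which divide~$M$ into two disks of total curvature~$2\pi$, there is one of least length, and it is a closed geodesic.
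In particular, all these curves have length at least~$\scg(M)$.
\end{theorem}

\section{Level sets of the difference of two squared distances} \label{sec:level}

Let $M$ be a convex surface of area~$A$ and diameter~$D$.
Fix two points $x,y \in M$ with $d(x,y)=D$ and define
\[
F = f_x - f_y.
\]
The function~$F$ attains its minimum~$-\frac{1}{2} D^2$ at~$x$ and its maximum~$\frac{1}{2} D^2$ at~$y$.
By Theorem~\ref{theo:comp}.\eqref{comp1},
\begin{equation} \label{eq:grad}
|\nabla F| \geq D
\end{equation}
almost everywhere.
Since the gradient of a Lipschitz function vanishes almost everywhere on each level set, all the level sets of~$F$ have zero area.

\medskip

Denote by~$\mathcal{H}^1$ the one-dimensional Hausdorff measure.

\begin{proposition} \label{prop:level}
For almost every $t \in \R$, we have
\[
\mathcal{H}^1(F^{-1}(t)) \leq \frac{2A}{D}.
\]
\end{proposition}

\begin{proof}
Fix $a<b$.
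Let $\chi:\R \to [0,1]$ be the continuous function which vanishes on~$(-\infty,a]$, is affine on~$[a,b]$ and is equal to~$1$ on~$[b,\infty)$.
Apply Theorem~\ref{theo:comp}.\eqref{comp3} to~$f_x$ with $\varphi = 1-\chi \circ F$, and to~$f_y$ with $\varphi = \chi \circ F$.
This gives
\begin{align*}
\frac{1}{b-a} \int_{\{a<F<b\}} \langle \nabla f_x, \nabla F \rangle & \leq 2 \int_M (1-\chi \circ F), \\
-\frac{1}{b-a} \int_{\{a<F<b\}} \langle \nabla f_y, \nabla F \rangle & \leq 2 \int_M \chi \circ F.
\end{align*}
The sum of these two inequalities reads
\[
\frac{1}{b-a} \int_{\{a<F<b\}} |\nabla F|^2 \leq 2A.
\]
By the coarea formula and~\eqref{eq:grad}, we obtain
\[
\frac{1}{b-a} \int_a^b \mathcal{H}^1(F^{-1}(t)) \, dt = \frac{1}{b-a} \int_{\{a<F<b\}} |\nabla F| \leq \frac{2A}{D}.
\]
The result follows from Lebesgue's differentiation theorem.
\end{proof}

In order to apply Theorem~\ref{theo:poincare}, we need to replace the level sets with smooth simple closed curves.

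\begin{lemma} \label{lem:connected}
If $|t| < \frac{1}{2} D^2$, then the sets $\{F<t\}$ and $\{F>t\}$ are connected.
\end{lemma}

\begin{proof}
Let $c$ be a unit speed minimizing geodesic from~$x$ to a point of~$\{F<t\}$.
By Theorem~\ref{theo:comp}.\eqref{comp2}, the function $F(c(r)) = \frac{1}{2} r^2 - f_y(c(r))$ is convex.
It is less than~$t$ at both ends, so $c$ lies in~$\{F<t\}$.
The same argument applies to~$\{F>t\}$ after exchanging~$x$ and~$y$.
\end{proof}

\begin{lemma} \label{lem:jordan}
Suppose that $|t| < \frac{1}{2} D^2$ and that $\mathcal{H}^1(F^{-1}(t))$ is finite.
For every $\varepsilon>0$, there exists a disk $\Omega \subseteq M$ with smooth boundary such that
\[
\length(\partial \Omega) \leq \mathcal{H}^1(F^{-1}(t)) + \varepsilon
\]
and such that the symmetric difference of~$\Omega$ and~$\{F<t\}$ has area at most~$\varepsilon$.
\end{lemma}

\begin{proof}
We use some standard facts from plane topology; see~\cite{why}.
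The compact set~$F^{-1}(t)$ separates~$x$ from~$y$ in the sphere, hence so does one of its connected components.
This component is a continuum of finite $\mathcal{H}^1$-measure, so it is locally connected.
It therefore contains a Jordan curve~$\gamma$ separating~$x$ from~$y$.
The curve~$\gamma$ is rectifiable, of length at most~$\mathcal{H}^1(F^{-1}(t))$.

Let $\Omega_0$ be the component of $M \setminus \gamma$ containing~$x$.
By Lemma~\ref{lem:connected}, it contains~$\{F<t\}$ and is disjoint from~$\{F>t\}$.
Thus, it agrees with~$\{F<t\}$ up to a set of zero area.

Identify $M \setminus \{y\}$ conformally with the complex plane and consider a conformal map from the unit disk onto~$\Omega_0$.
Since $\gamma$ is rectifiable, the derivative of this map lies in the Hardy space~$H^1$; see~\cite[Chapter~6]{pom}.
Hence the length in~$M$ of the image of the circle of radius~$r$ tends to~$\length(\gamma)$ as $r \to 1$.
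We take for~$\Omega$ the image of the disk of radius~$r$, with $r$ close to~$1$.
\end{proof}

\section{Proof of the main theorem} \label{sec:proof}

We first establish the inequality~\eqref{eq:main}, then we examine its extremal cases.

\begin{proof}[Proof of the inequality~\eqref{eq:main}]
Suppose first that $K>0$, and keep the notation of Section~\ref{sec:level}.
As the level sets of~$F$ have zero area, the total curvature of~$\{F<t\}$ varies continuously from~$0$ to~$4\pi$ when $t$ runs over $[-\frac{1}{2} D^2, \frac{1}{2} D^2]$.
Choose~$t_0$ so that the open set $\Omega = \{F<t_0\}$ has total curvature~$2\pi$.

Apply Lemma~\ref{lem:jordan} to a sequence of levels which converge to~$t_0$ and satisfy the bound of Proposition~\ref{prop:level}.
We obtain disks~$\Omega_n$ with smooth boundary, whose characteristic functions converge in~$L^1$ to the characteristic function of~$\Omega$, such that
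\begin{equation} \label{eq:limsup}
\limsup_{n \to \infty} \, \length(\partial \Omega_n) \leq \frac{2A}{D}.
\end{equation}

Let us adjust their total curvature.
The characteristic function of~$\Omega$ is not constant as a distribution and $K$ is positive.
Hence there exists a smooth vector field~$Y$ on~$M$ with $\int_\Omega {\rm div}(KY) \neq 0$.
Denote its flow by~$\phi_s$.
The function $s \mapsto \int_{\phi_s(\Omega)} K$ is equal to~$2\pi$ at $s=0$ and has a nonzero derivative there.
It is the locally uniform limit of the continuous functions $s \mapsto \int_{\phi_s(\Omega_n)} K$.
Therefore, there is a sequence $s_n \to 0$ such that $\phi_{s_n}(\Omega_n)$ has total curvature exactly~$2\pi$ for $n$ large.
By Theorem~\ref{theo:poincare},
\[
\scg(M) \leq \length(\phi_{s_n}(\partial \Omega_n)).
\]
The Lipschitz constant of~$\phi_{s_n}$ tends to~$1$, so \eqref{eq:limsup} yields $\scg(M) \leq 2A/D$.

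\medskip

Now, let $g$ be a metric with $K \geq 0$.
Let $\bar{K}>0$ be the mean value of~$K$ and let $\psi$ be a solution of $\Delta \psi = K - \bar{K}$.
For $0<\varepsilon<1$, the metric $g_\varepsilon = e^{2 \varepsilon \psi} g$ has curvature
\[
e^{-2 \varepsilon \psi} \left( (1-\varepsilon) K + \varepsilon \bar{K} \right) > 0,
\]
so it satisfies~\eqref{eq:main}.
As $\varepsilon \to 0$, the metrics~$g_\varepsilon$ converge smoothly to~$g$ and their injectivity radii stay bounded away from zero.
A sequence of shortest closed geodesics of these metrics therefore subconverges to a nonconstant closed geodesic of~$g$, whose length is at most~$2A/D$.
\end{proof}

The following proposition completes the proof of Theorem~\ref{theo:main}.
For the equilateral triangle, the example goes back to Calabi and Croke; see~\cite{cro88}.

\begin{proposition} \label{prop:sharp}
Let $T$ be a flat triangle with longest side of length~$a$, and let $h$ be the corresponding altitude.
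There exist convex surfaces~$M_\varepsilon$ such that, as $\varepsilon \to 0$,
\[
\area(M_\varepsilon) \to ah, \qquad \diam(M_\varepsilon) \to a, \qquad \scg(M_\varepsilon) \to 2h.
\]
\end{proposition}

\begin{proof}
The double of~$T$ has area~$ah$.
Its vertices $x_1,x_2,x_3$ are conical points of curvature $2\pi - 2\alpha_i$, where the~$\alpha_i$ are the angles of~$T$.
Replace the $\varepsilon$-neighborhood of~$x_i$ with a smooth nonnegatively curved cap~$C_i$ of revolution, of diameter~$O(\varepsilon)$.
The resulting convex surface~$M_\varepsilon$ is flat outside the caps.
Its area tends to~$ah$ and its diameter is at least $a-O(\varepsilon)$.

The total curvature of one cap is less than~$2\pi$, while that of two caps is greater than~$2\pi$.
Let $\gamma$ be a shortest closed geodesic of~$M_\varepsilon$.
It is simple by~\cite{CC}, so each of its sides has total curvature~$2\pi$.
Hence $\gamma$ meets some cap~$C_i$.
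If it meets no other cap, then the two other caps lie on different sides of~$\gamma$, and $\gamma$ crosses the edge of~$T$ opposite to~$x_i$.
If it meets another cap, then it comes within distance~$O(\varepsilon)$ of this edge.
Since $h$ is the smallest altitude of~$T$, in both cases
\[
\scg(M_\varepsilon) \geq 2h - O(\varepsilon).
\]
By~\eqref{eq:main}, our lower bounds on $\diam(M_\varepsilon)$ and $\scg(M_\varepsilon)$ are both asymptotically attained.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:CC}]
By assumption, $D \geq 2^{\frac{1}{2}} \, 3^{-\frac{1}{4}} \sqrt{A}$.
Thus,
\[
\scg(M) \leq \frac{2A}{D} \leq 2^{\frac{1}{2}} \, 3^{\frac{1}{4}} \, \sqrt{A}.
\]
To see that the constant is optimal, apply Proposition~\ref{prop:sharp} to the isosceles triangle with base $a=1$ and altitude $h<\frac{\sqrt{3}}{2}$.
For $\varepsilon$ small, the surface~$M_\varepsilon$ satisfies the assumption of the corollary.
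The ratio $\scg(M_\varepsilon)^2/\area(M_\varepsilon)$ tends to~$4h$, which can be made arbitrarily close to~$2\sqrt{3}$.
\end{proof}

\begin{remark}
On the unit round sphere, the inequality~\eqref{eq:main} reads $2\pi \leq 8$, whereas the conjectured bound~\eqref{eq:CC} is about~$6.6$.
Hence Theorem~\ref{theo:main} alone cannot give the conjecture for all convex surfaces.
\end{remark}

\section{Sweepouts and their resolutions} \label{sec:sweepouts}

This section sets up the objects used in the proof of Theorem~\ref{theo:cross}.
Here $M$ is an arbitrary oriented Riemannian two-sphere, scaled so that $\area(M)=1$, and $L=\scg(M)$.

\medskip

Let $\Lambda$ be the space of loops $w:\R/\Z \to M$ of Sobolev class~$W^{1,2}$, and let $E(w)=\int_0^1 |w'|^2$ be the energy.
Integrating the area form over a singular disk bounded by~$w$ defines a continuous map
\[
\mathcal{A}:\Lambda \to \R/\Z.
\]
Let $\mathcal{N} \subseteq \Lambda$ be the set of loops with $E(w) \leq L^2$ which are not nonconstant closed geodesics.

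\begin{lemma} \label{lem:lift}
The restriction of~$\mathcal{A}$ to~$\mathcal{N}$ has a continuous lift $\widehat{\mathcal{A}}:\mathcal{N} \to \R$ which is invariant under translations of the parameter.
If $E(w)$ is small enough, then $\widehat{\mathcal{A}}(w)$ is the algebraic area enclosed by~$w$ in a small ball containing it.
\end{lemma}

\begin{proof}
The last condition defines a continuous lift on $\{E<\eta\}$ for some $\eta>0$.
Consider the negative gradient flow of~$E$, which satisfies the Palais-Smale condition; see~\cite{kli}.
It preserves~$\mathcal{N}$ and takes every $w \in \mathcal{N}$ instantly into $\{E<L^2\}$.
Since $E$ has no critical value in~$(0,L^2)$, the trajectory of~$w$ enters $\{E<\eta\}$ after some time~$T$.
Define~$\widehat{\mathcal{A}}(w)$ by lifting~$\mathcal{A}$ backwards along this trajectory.
The result does not depend on~$T$, and the same~$T$ works for all loops close to~$w$, so $\widehat{\mathcal{A}}$ is continuous.
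The invariance holds because the flow commutes with translations of the parameter.
\end{proof}

From now on, closed curves are parametrized with constant speed and considered up to translation of the parameter.

Let $c$ and~$c'$ be two oriented unstable simple closed geodesics of length~$L$ with distinct images.
They are transverse to each other.
Let $Q=[-1,1]^2$.

\begin{lemma} \label{lem:sweep}
There exist smooth families $(u_t)_{|t| \leq 1}$ and $(v_s)_{|s| \leq 1}$ of oriented smooth simple closed curves, bounding closed disks~$U_t$ and~$V_s$ on their left, with the following properties.
\begin{enumerate}
\item We have $u_0=c$ and $v_0=c'$. All the other curves are shorter than~$L$. \label{sw1}
\item The four curves $u_{\pm 1}$, $v_{\pm 1}$ are geodesic circles of the same arbitrarily small length~$\varepsilon$, bounding disjoint small disks. All the other curves are longer than~$\varepsilon$. The disks $U_{-1}$, $V_{-1}$ and the complements of $U_1$, $V_1$ are these small disks. \label{sw2}
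\item If a curve of one family meets an end circle of the other family, then it is longer than~$3\varepsilon$. Furthermore, it meets the corresponding small disk along a single arc, possibly a point, of length at most~$\varepsilon$, which has only its endpoints on the circle. \label{sw3}
\item The set $u_t \cap v_s$ is finite for every $(t,s) \in Q$. The curves $u_t$ and~$v_s$ are transverse unless $(t,s)$ lies in a finite graph $B \subseteq Q$, which avoids the origin and the corners. Along each open edge of~$B$, there is a single quadratic tangency, which splits into two crossings on one side of the edge and disappears on the other side. \label{sw4}
\end{enumerate}
\end{lemma}

\begin{proof}
The first eigenfunction of the Jacobi operator of~$c$ is positive and its eigenvalue is negative.
The corresponding normal variation defines~$u_t$ for $|t|$ small.
For $t \neq 0$, these curves are shorter than~$L$ and disjoint from~$c$.
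We choose the sign of~$t$ so that $u_t$ lies in~$U_0$ for $t<0$.

Continue on each side by the curve shortening flow.
The curves remain simple and disjoint from~$c$.
By Grayson's theorem~\cite{gra}, they either shrink to a point or subconverge to a closed geodesic.
The latter is impossible, since their length is less than~$L$ and decreases.
Once a curve lies in a small normal coordinate ball, we contract it further by homotheties, then deform it into a geodesic circle by a suitably rescaled isotopy of the plane.
Its length stays below~$L$.
We move this small circle to a prescribed center and shrink it concentrically.
Do the same with~$c'$, choosing four distinct centers outside $c \cup c'$, and reparametrize so that the families are smooth.

Stop the four concentric contractions when the length reaches~$\varepsilon$.
The curves of one family which pass near a center of the other one lie in a compact family of smooth embedded curves, independent of~$\varepsilon$.
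At the scale~$\varepsilon$, each of them is a single almost straight arc.
Hence \eqref{sw1}, \eqref{sw2} and~\eqref{sw3} hold for $\varepsilon$ small enough.

These properties persist under small smooth perturbations of the families supported away from the parameters $-1,0,1$.
When $t$ and~$s$ are both close to $\{-1,0,1\}$, the curves $u_t$ and~$v_s$ are already transverse.
By the multijet transversality theorem, a generic such perturbation satisfies~\eqref{sw4}.
The vertices of~$B$ account for the finitely many cubic tangencies and simultaneous tangencies.
\end{proof}

A tangency between $u_t$ and~$v_s$ is \emph{direct} if the orientations of the two curves agree at the point of contact, and \emph{inverse} otherwise.
For $(t,s) \in Q \setminus B$, define
\[
\ell(t,s) = \chi \big( \overline{U_t \setminus V_s} \big)
\]
where $\chi$ is the Euler characteristic.
If $u_t$ and~$v_s$ intersect, this is the number of components of $U_t \setminus V_s$.

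\begin{lemma} \label{lem:ell}
The integer~$\ell$ increases by~$1$ when two crossings are created at a direct tangency.
It does not change at an inverse tangency.
\end{lemma}

\begin{proof}
In local coordinates $(x,y)$, we have $U_t=\{y \geq 0\}$ and $v_s$ is the graph of $q(x)=\pm(x^2-\lambda)$, where $\lambda$ passes from negative to positive values.
At a direct tangency, $U_t \setminus V_s$ is locally $\{0 \leq y < q(x)\}$.
Depending on the sign, either a band is cut or a disk is created.
At an inverse tangency, $U_t \setminus V_s$ is locally the region above the graph of $\max\{0,q\}$, whose topology does not change.
\end{proof}

\begin{definition}
Let $(t,s) \in Q \setminus B$ and $S \subseteq u_t \cap v_s$.
Travel along $u_t \cup v_s$ in the positive direction, switching from one curve to the other exactly at the points of~$S$.
This decomposes $u_t \cup v_s$ into closed curves, which need not be simple.
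We say that $S$ is a \emph{state} if there are exactly two of them.
The unordered pair $\{w,w'\}$ formed by these two curves is the \emph{resolution} of~$S$.
\end{definition}

Each switch changes the number of closed curves by one, so the cardinality of a state is even.
The empty set is a state, with resolution $\{u_t,v_s\}$.
For every resolution, we have $w+w'=u_t+v_s$ as one-cycles and
\begin{equation} \label{eq:sum}
\length(w) + \length(w') = \length(u_t) + \length(v_s).
\end{equation}

Triangulate~$Q$ so that $B$ lies in the one-skeleton.
Over the interior of a triangle, the crossings depend continuously on~$(t,s)$, so we can speak of the states of this triangle.
Since all the sets $u_t \cap v_s$ are finite, the crossings extend continuously to the closed triangle.
So do the resolutions, in the topology of~$\Lambda$, although one of their curves may become constant on the boundary.
These limits are also called resolutions.
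The two curves of a resolution have no arc in common and are not both constant, so they are always distinct.

\section{Intersections of shortest closed geodesics} \label{sec:cross}

We now prove Theorem~\ref{theo:cross}, with the notation of Section~\ref{sec:sweepouts}.

\medskip

Suppose that $c$ and~$c'$ meet in $2k \geq 4$ points.
The $k$ arcs of~$c'$ lying in~$U_0$ cut this disk into $k+1 \geq 3$ pieces, each contained in one side of~$c'$.
After reversing the orientation of~$c'$ if necessary, we can assume that
\[
\ell_0 := \ell(0,0) \geq 2.
\]

For $j \geq 0$ and $\ell \in \Z$, let $a_j(\ell) \in \Z/2\Z$ be the coefficient of~$X^{\ell_0-1-j}$ in the formal power series $(1+X)^{\ell_0-\ell}$.
Then
\begin{equation} \label{eq:pascal}
a_j(\ell) = a_j(\ell+1) + a_{j+1}(\ell+1)
\end{equation}
and, because $\ell_0 \geq 2$,
\begin{equation} \label{eq:values}
a_0(1)=1, \qquad a_0(\ell_0)=0.
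\end{equation}

\begin{definition}
A \emph{cell} is a triangle~$\sigma$ of~$Q$ together with a state~$S$ of~$\sigma$ such that $a_j(\ell)=1$, where $|S|=2j$ and $\ell$ is evaluated in the interior of~$\sigma$.
A \emph{side} of a cell is an edge of~$\sigma$ together with the restriction to this edge of the family of resolutions of~$S$.
\end{definition}

\begin{claim} \label{claim:cycle}
Consider a side lying over an edge~$e$ not contained in~$\partial Q$, neither of whose curves is constant all along~$e$.
Then this side belongs to an even number of cells.
\end{claim}

\begin{proof}
If $e$ is not contained in~$B$, the two triangles adjacent to~$e$ have the same states and the same value of~$\ell$, and the claim is clear.

Otherwise, denote these triangles by~$\sigma_-$ and~$\sigma_+$, where $\sigma_+$ has two additional crossings~$P$ and~$P'$.
Let $\ell$ be the value on~$\sigma_-$, and let $S$ range over the sets of crossings of~$\sigma_-$.

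The subsets $S \cup \{P\}$ and $S \cup \{P'\}$ over~$\sigma_+$ give the same number of closed curves and have the same limit over~$e$, in which one switches at the point of tangency.
They also have the same cardinality.
Hence either both or neither of them define a cell, and their contributions cancel out.

The subset~$S$ is a state of~$\sigma_-$ if and only if it is a state of~$\sigma_+$, and in this case the two resolutions agree over~$e$.
Write $|S|=2j$ when it is a state.
It remains to group these states with the subset $S \cup \{P,P'\}$ over~$\sigma_+$.

If the tangency is direct, a curve which switches at~$P$ and~$P'$ returns to its initial strand.
Thus, $S \cup \{P,P'\}$ is a state exactly when $S$ is, and it has the same limit over~$e$.
By Lemma~\ref{lem:ell}, the number of cells among these three states is congruent to
\[
a_j(\ell) + a_j(\ell+1) + a_{j+1}(\ell+1),
\]
which vanishes by~\eqref{eq:pascal}.

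If the tangency is inverse, then $\ell$ takes the same value on~$\sigma_-$ and~$\sigma_+$, and the two states given by~$S$ cancel out.
Switching at both~$P$ and~$P'$ makes the small bigon between these points into a closed curve, which is constant over~$e$.
Such states do not contribute to the side under consideration.
\end{proof}

A \emph{tie} of a cell is a point~$(t,s)$ of its closed triangle at which the two curves $w$ and~$w'$ of the resolution have the same length.

\begin{claim} \label{claim:tie}
At a tie, both $w$ and~$w'$ belong to~$\mathcal{N}$.
\end{claim}

\begin{proof}
By~\eqref{eq:sum} and Lemma~\ref{lem:sweep}.\eqref{sw1}, their common length is at most~$L$, with equality only if $(t,s)=(0,0)$.
On the triangles containing the origin, we have $\ell=\ell_0$.
By~\eqref{eq:values}, the state of the cell is then nonempty.
Hence each of the two curves switches at a transverse crossing of~$c$ and~$c'$.
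It has a corner there and is not a geodesic.
\end{proof}

We can therefore define the \emph{degree} of a tie as
\[
\area(U_t) + \area(V_s) - \widehat{\mathcal{A}}(w) - \widehat{\mathcal{A}}(w').
\]
This is an integer, since $w+w'=u_t+v_s$ as one-cycles.
By Lemma~\ref{lem:lift}, it is continuous on the compact set of ties of each cell.
After subdividing the triangulation, we can assume that all the ties of a given cell have the same degree, and that $u_t$ and~$v_s$ are disjoint over the triangles containing a corner of~$Q$.

\begin{claim} \label{claim:boundary}
Ties over~$\partial Q$ can only occur at the four corners.
Only the corner $(-1,-1)$ carries a tie of degree zero.
Each triangle containing this corner supports exactly one cell, with resolution $\{u_t,v_s\}$.
\end{claim}

\begin{proof}
By symmetry, we can assume that $t=\pm 1$.
The resolution $\{u_t,v_s\}$ gives a tie only if $s=\pm 1$, by Lemma~\ref{lem:sweep}.\eqref{sw2}.
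By Lemma~\ref{lem:sweep}.\eqref{sw3}, any other resolution contains a curve made of an arc of the circle~$u_t$ and the arc of~$v_s$ in the small disk.
This curve has length at most~$2\varepsilon$, while the total length~\eqref{eq:sum} exceeds~$4\varepsilon$.
So there is no tie.

Near the corners, the curves are disjoint and the only state is the empty one.
By Lemma~\ref{lem:lift}, the difference $\area(U_t) - \widehat{\mathcal{A}}(u_t)$ is equal to~$0$ for $t=-1$ and to~$1$ for $t=1$.
The same holds for~$v_s$.
Thus, the degree vanishes at~$(-1,-1)$ and at no other corner.
Near $(-1,-1)$, the disks $U_t$ and~$V_s$ are disjoint, so $\ell=1$, and the empty state defines a cell by~\eqref{eq:values}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:cross}]
For every vertex of the triangulation and every resolution over this vertex, mark the shorter of its two curves.
If their lengths are equal, mark one of them once and for all.
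Say that a side is \emph{odd} if the marked curve at one endpoint, followed continuously along the side, becomes the unmarked curve at the other endpoint.

By the intermediate value theorem, every odd side contains a tie.
In particular, neither of its curves is constant all along it.
All its ties have the same degree, which we call the degree of the side.

Let $N$ be the number of pairs formed by a cell and an odd side of degree zero of this cell.
The two curves of a cell can be labeled continuously over its whole triangle, so each cell has zero or two odd sides.
If it has two, they have the same degree.
Hence $N$ is even.

On the other hand, by Claim~\ref{claim:cycle}, the edges not contained in~$\partial Q$ contribute an even number to~$N$.
By Claim~\ref{claim:boundary}, the only edges of~$\partial Q$ which can contribute are the two edges containing the corner $(-1,-1)$, and each of them carries a side of exactly one cell.
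At the other endpoint of the edge in $\{t=-1\}$, the marked curve is~$u_t$.
At the other endpoint of the edge in $\{s=-1\}$, it is~$v_s$.
Whichever curve is marked at the corner, exactly one of these two sides is odd, and its degree is zero.
Hence $N$ is odd.
This contradiction shows that $c$ and~$c'$ meet in at most two points.

\medskip

Suppose now that $K>0$.
The shortest closed geodesics are simple by~\cite{CC}, and the unit normal field shows that they are unstable.
Two of them cannot be disjoint, since they would bound an annulus of zero total curvature.
Being transverse, they meet in an even number of points, hence in exactly two.
\end{proof}

\section{Spheres with many shortest closed geodesics} \label{sec:many}

In this last section, we derive Theorem~\ref{theo:many} by counting the intersections of the shortest closed geodesics in two ways.

\medskip

The following estimate is a special case of the Riesz rearrangement inequality on the circle; see~\cite{BT}.

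\begin{lemma} \label{lem:riesz}
If $J \subseteq \R/\pi\Z$ has measure~$m$, then
\[
\int_J \int_J |\sin(\theta-\theta')| \, d\theta \, d\theta' \geq 2 \, (m-\sin m).
\]
\end{lemma}

\begin{proof}
The kernel $1-|\sin(\theta-\theta')|$ is a decreasing function of the distance between $\theta$ and~$\theta'$ in~$\R/\pi\Z$.
By the rearrangement inequality, among the sets of measure~$m$, its integral over $J \times J$ is maximal when $J$ is an arc.
For an arc, the stated inequality is an equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:many}]
Let $L=\scg(M)$ and $A=\area(M)$.
Denote by $d\lambda = d\theta \, dx$ the Liouville measure on the unit tangent bundle, of total mass~$2\pi A$.
The set~$\Sigma$ of unit vectors tangent to shortest closed geodesics is closed, and invariant both under the geodesic flow and under $\xi \mapsto -\xi$.
By assumption, $\lambda(\Sigma)=2\pi p A$.
Let $\Sigma_x$ be its fiber over $x \in M$, and let $m(x) \in [0,\pi]$ be half the measure of~$\Sigma_x$.
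The mean value of~$m$ over~$M$ is~$\pi p$.

For $\xi \in \Sigma$, let $\gamma_\xi:\R/L\Z \to M$ be the simple closed geodesic tangent to~$\xi$.
Denote by $n(\xi,\xi')$ the number of transverse intersections of~$\gamma_\xi$ and~$\gamma_{\xi'}$.
By Theorem~\ref{theo:cross}, we have $n(\xi,\xi') \leq 2$, so
\begin{equation} \label{eq:upper}
\int_\Sigma \int_\Sigma n(\xi,\xi') \, d\lambda(\xi) \, d\lambda(\xi') \leq 2 \, (2\pi p A)^2.
\end{equation}

The flux of the Liouville measure under the geodesic flow through a curve has density $|\sin \alpha| \, d\alpha \, dr$, where $r$ is the arc length and $\alpha$ is the angle with the curve.
Since $\Sigma$ is invariant, counting the crossings which occur during a time~$L$ gives
\[
\int_\Sigma n(\xi,\xi') \, d\lambda(\xi) = L \int_0^L \int_{\Sigma_{\gamma_{\xi'}(r)}} |\sin \angle(\xi,\gamma_{\xi'}'(r))| \, d\xi \, dr
\]
for every $\xi' \in \Sigma$.
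Integrate over~$\xi'$ and use the invariance of~$\lambda$ and~$\Sigma$ once more.
We obtain
\[
\int_\Sigma \int_\Sigma n(\xi,\xi') \, d\lambda(\xi) \, d\lambda(\xi') = L^2 \int_M \int_{\Sigma_x} \int_{\Sigma_x} |\sin(\theta-\theta')| \, d\theta \, d\theta' \, dx.
\]
Each fiber~$\Sigma_x$ is a double cover of a subset of~$\R/\pi\Z$ of measure~$m(x)$.
By Lemma~\ref{lem:riesz}, and Jensen's inequality for the convex function $m \mapsto m-\sin m$ on~$[0,\pi]$, the right-hand side is at least
\[
8 L^2 \int_M (m-\sin m) \geq 8 L^2 A \, (\pi p - \sin(\pi p)).
\]
Comparing with~\eqref{eq:upper} yields~\eqref{eq:many}.

For a Zoll metric, we have $p=1$ and $n(\xi,\xi')=2$ almost everywhere, so all the inequalities above are equalities.
This recovers Weinstein's identity $L^2=\pi A$; see~\cite{wei}.

Finally, the derivative of $x \mapsto x^2/(x-\sin x)$ on $(0,\pi)$ has the sign of $\cos \frac{x}{2} \, (x \cos \frac{x}{2} - 2 \sin \frac{x}{2})$, which is negative.
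The value of this function at $x=\frac{3\pi}{4}$ is less than $3.37 < 2\sqrt{3}$.
Hence \eqref{eq:many} implies~\eqref{eq:CC} when $p \geq \frac{3}{4}$.
\end{proof}

\end{document}
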